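\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\numberwithin{equation}{section}
\def\P{\mathbb P}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\F{\mathbb F}
\def\cH{\mathcal H}
\def\cM{\mathcal M}
\def\cO{\mathcal O}
\def\cP{\mathcal P}
\def\cQ{\mathcal Q}
\def\ot{\mathbin{\tilde\otimes}}
\DeclareMathOperator{\dec}{dec}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\tr}{tr}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Remark}{Remark}[section]

\begin{document}

\title{Dimension-free tests for separability and for all algebraic structures in covariance operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Structures such as separability are imposed on the covariance of a random surface when the sample is too small to estimate it. We show that such a sample can nevertheless be large enough to check the assumption. We consider all models described by boundedly many equations in sums and tensor products. They include separability with several factors, sums of separable terms, Tucker and tensor train formats, and separable models with additional factors or a nugget. From $N$ observations we construct one estimator which recovers the Hilbert--Schmidt distance of the covariance $C$ to all these models, up to a factor $1\pm\varepsilon$ and an error of order $\|C\|/\sqrt N$. Only a fourth moment bound is required. The constants are not explicit, but they depend neither on the dimension, nor on the spectrum of $C$, nor on singularities of the model. The resulting tests are minimax rate optimal, and for each fixed system of equations the rate is attained in polynomial time. The result fails if the equations may contain a product of operators.
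\end{abstract}

\section{Introduction}\label{sec1}

The covariance operator $C$ of an image, a spectrogram or a space-time field usually has far more entries than there are observations. It is therefore given a structure, most often the separable one $C=C_1\ot C_2$. When this is too restrictive, one uses sums of separable terms [see \citet{MSP,PR}], tensor train formats [see \citet{PPRN}], or adds factors and a nugget. Such an assumption should be validated, and this has to be done in a situation where $C$ cannot be estimated.

For separability, tests were developed by \citet{APT} and \citet{CKR}. \citet{BD} start from the squared Hilbert--Schmidt distance between $C$ and the separable operators, and derive the limit distribution of a plug-in estimate of a tractable upper bound for it. \citet{DDK} give confidence intervals for measures of this type. These results concern a fixed distribution and $N\to\infty$. The rate $N^{-1/2}$ of the empirical covariance hides the effective dimension: for Gaussian white noise on a $p\times q$ grid its relative error is about $\sqrt{pq/N}$. The high-dimensional tests of \citet{SH} and \citet{MMR} whiten the data by a separable maximum likelihood estimate. They are exact if the generating law is known, and are shown to be consistent for $N$ proportional to $pq$. They rest on an invariance which the richer models lack. General polynomial hypotheses, including singular ones, are treated by \citet{SDL}, who control the level of a maximum statistic over a list of constraints. For the simple hypothesis $C=I$ it is known that the dimension is no obstacle, the optimal separation being $\|C\|/\sqrt N$ [see \citet{CM} and also \citet{CZZ}]. A dimension-free product test in the different sampling model of quantum states is due to \citet{HM}.

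In this paper we show that the rate for the simple hypothesis is attained for \emph{every} algebraic covariance model, and that the distance $d(C,\cM)$ to the model can be estimated as well. We construct an operator $\widetilde C$ such that, with probability at least $1-\alpha$,
\begin{equation}\label{intro}
\big|d(\widetilde C,\cM)-d(C,\cM)\big|\le\varepsilon\,d(C,\cM)+K\|C\|\sqrt{\frac{L\log(2/\alpha)}{N}}
\end{equation}
for all models $\cM$ of size $m$ at once. Here $L$ bounds a standardized fourth moment ($L=2$ for Gaussian data), and $K$ depends only on $m$ and $\varepsilon$. In general $\widetilde C$ is far from $C$. It merely has the same algebraic structure.

Three facts are combined in the proof. The distance to a model can be read off from the signs of finitely many polynomials in Gaussian evaluations of $C$. The law of these signs is controlled by finitely many moments. These moments have unbiased estimators whose variance does not involve the dimension. For the first fact we build on ideas from randomized low rank approximation [see \citet{Sar,SWZ}] and from commutative algebra [see \citet{AH,ESS,BDE}].

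Section \ref{sec2} introduces the models and reduces distances to moments. In Section \ref{sec3} we prove \eqref{intro} and derive the tests. Section \ref{sec4} shows that the rate is optimal and that the class of models cannot be extended by operator products. The proofs of the auxiliary results are collected in Appendix \ref{app}.

\section{Tensors and the distance to a covariance model}\label{sec2}

Let $X$ be a random element of $\cH=H_1\otimes\dots\otimes H_k$, where the $H_i$ are real separable Hilbert spaces of finite or infinite dimension. Surfaces correspond to $k=2$. Put $H=H_0\oplus H_1\oplus\dots\oplus H_k$ with an auxiliary space $H_0=\ell^2$. For a finite set $J$ let $H^J$ be the Hilbert tensor power of $H$ with slots labelled by $J$, and let $H^j=H^{[j]}$, where $[j]=\{1,\dots,j\}$. Its elements are tensors of order $j$. We write $\|\cdot\|$ for the Hilbert norm, which for an operator is the Hilbert--Schmidt norm, and $\ot$ for the tensor product of operators. The covariance $C$ of $X$ is an element of $\cH\otimes\cH\subset H^{2k}$.

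Let $g_1,g_2,\dots$ be independent isonormal Gaussian processes on $H$. To \emph{evaluate} a slot at $g_a$ means to replace the vector $h$ in this slot by the number $g_a(h)$. Different slots of a tensor are always evaluated at different processes. Evaluation of the slots in $J'\subset J$ then extends to a linear isometry from $H^J$ into $L^2(\Omega;H^{J\setminus J'})$.

We use two standard inequalities for a Gaussian polynomial $W$ of degree at most $D$ (a sum of Wiener chaoses of orders at most $D$):
\begin{equation}\label{gauss}
\|W\|_{L^r}\le(r-1)^{D/2}\|W\|_{L^2}\quad(r\ge2),\qquad
\P\big(|W|\le t\|W\|_{L^2}\big)\le cD\,t^{1/D}.
\end{equation}
The first also holds for Hilbert space valued $W$ [see \citet{Jan}]. The second holds for real $W\ne0$ [see \citet{CW}]. The letter $c$ denotes constants which never depend on the spaces or tensors involved.

\subsection{Algebraic models}

A \emph{tensor polynomial} is a real linear combination of tensor products of its arguments, with arbitrarily permuted slots, in which all terms have the same order. Slots are never contracted. Fix $m\ge2k$ and a list $\Delta=(\Delta_1,\dots,\Delta_m)$ of known tensors over $H_1\oplus\dots\oplus H_k$, possibly zero. A \emph{system of size $m$} is a list $F=(F_0,\dots,F_m)$ of tensor polynomials in $\Delta$ and in unknown tensors $\tau=(\tau_1,\dots,\tau_m)$. All tensors and polynomials have orders in $[m]$, and $F_0$ has order $2k$. The system defines the set
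\[
\cM_F=\big\{F_0(\tau,\Delta)\;\big|\;F_1(\tau,\Delta)=0,\dots,F_m(\tau,\Delta)=0\big\}.
\]
An \emph{algebraic model of size $m$} is any nonempty union $\cM$ of such sets. Thus the scalar coefficients of $F$ may be restricted in any way. We measure the deviation from the model by
\[
d(\theta,\cM)=\inf\{\|\theta-\theta'\|\mid\theta'\in\cM\}.
\]
In applications each slot is assigned to one of the spaces $H_1,\dots,H_k$, consistently over the terms of each $F_i$. Restricting the unknowns accordingly does not change $d(\theta,\cM)$ for $\theta\in\cH\otimes\cH$, because projecting each slot onto its space preserves the equations and does not increase $\|\theta-F_0(\tau,\Delta)\|$.

\begin{Remark}\label{examples}
The following models are algebraic, with a size independent of the dimension.
\begin{itemize}
\item[(a)] Separability, $C=C_1\ot\dots\ot C_k$. For $k=2$, $d^2(C,\cM)$ is the minimum distance from which \citet{BD} start.
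\item[(b)] $C=\sum_{r_1,\dots,r_k\le R}b_{r_1\dots r_k}C_{1r_1}\ot\dots\ot C_{kr_k}$, where $b$ ranges over any set. This covers sums of $R$ separable terms and the Tucker, tensor train and hierarchical formats of bounded ranks.
\item[(c)] $C=C_1\ot C_2+\sum_{r\le R}u_r\otimes u_r+\sigma^2I$ with $u_r\in\cH$, and the Kronecker sum $C=C_1\ot I+I\ot C_2$. Here the spaces are finite-dimensional and the identities belong to $\Delta$.
\item[(d)] Full symmetry $c(s,t,s',t')=c(s,t',s',t)$ of the kernel, and any other polynomial identity between values of the kernel in which each argument occurs once in each term.
\end{itemize}
Sums and nonempty intersections of algebraic models are again algebraic. The definition does not cover stationarity, bandedness, or positivity constraints on factors of unbounded rank.
\end{Remark}

\subsection{Distances and moments}

For $\theta\in H^{2k}$ let $x_n(\theta)$ be the finite random vector of all complete evaluations of $\theta,\Delta_1,\dots,\Delta_m$ at members of $\{g_1,\dots,g_n\}$. Let $\cP_n$ be the space of real polynomials of degree at most $n$ in this vector. We write $\theta\sim_n\theta'$ if
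\begin{equation}\label{sim}
\big|\E p(x_n(\theta))-\E p(x_n(\theta'))\big|\le\frac{\|p(x_n(\theta))\|_{L^2}+\|p(x_n(\theta'))\|_{L^2}}{n}
\quad\text{for all }p\in\cP_n.
\end{equation}
The error is relative to the size of $p$. For this reason the relation is informative also at points very close to a model or to its singularities.

The main result of this section needs two auxiliary statements, which are proved in Sections \ref{a3} and \ref{a4}. In the first we identify $F$ with its vector of coefficients.

\begin{prop}\label{signs}
Fix $m$, $\varepsilon>0$ and the orders of all tensors and polynomials in a system. There are $n_0$, a vector $p=(p_1,\dots,p_l)$ of real polynomials in $(x,F,\eta)$ and a set $\Sigma\subset\{-1,0,1\}^l$ such that for all $\theta,\Delta,F$ and $\eta>0$
\[
\P\big(\sign p(x_{n_0}(\theta),F,\eta)\in\Sigma\big)\;
\begin{cases}\ge3/4&\text{if }d(\theta,\cM_F)<\eta,\\ \le1/4&\text{if }d(\theta,\cM_F)\ge(1+\varepsilon)\eta.\end{cases}
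\]
\end{prop}

The moment problem for a Gaussian polynomial can be indeterminate, and we therefore use correlated copies. Let $W=W(G)$ be an $\R^l$-valued polynomial of degree at most $D$ in an isonormal process $G$. Call $W$ \emph{admissible} if each coordinate either vanishes or has $L^2$-norm in $[1/2,2]$. A \emph{replica moment} of $W$ is a number
\begin{equation}\label{replica}
\E\big[W_{i_1}(G^1)\cdots W_{i_M}(G^M)\big],
\end{equation}
where $G^1,\dots,G^M$ are jointly Gaussian with $\E G^u(h)G^v(h')=r_{uv}\langle h,h'\rangle$. It is indexed by $(i_1,\dots,i_M)$ and the correlation matrix $r$.

\begin{prop}\label{determinacy}
For all $l,D$ there are $\gamma>0$ and a finite set $\mathcal I$ of such indices with the following property. If $W,W'$ are admissible and their replica moments with indices in $\mathcal I$ differ by at most $\gamma$, then $|\P(\sign W\in\Sigma)-\P(\sign W'\in\Sigma)|<1/2$ for every $\Sigma\subset\{-1,0,1\}^l$.
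\end{prop}

\begin{thm}\label{det}
For all $m$ and $\varepsilon>0$ there is $n=n(m,\varepsilon)$ such that $\theta\sim_n\theta'$ implies
\[
d(\theta,\cM)\le(1+\varepsilon)\,d(\theta',\cM)
\]
for every algebraic model $\cM$ of size $m$.
\end{thm}

\begin{proof}
It suffices to treat $\cM=\cM_F$, and there are finitely many choices of orders. Suppose the inequality fails, and choose $\eta$ with $d(\theta',\cM_F)<\eta$ and $d(\theta,\cM_F)\ge(1+\varepsilon)\eta$. Regard the polynomials $p_i$ of Proposition \ref{signs} as functions of $x$. Let $a_i$ and $a_i'$ be their $L^2$-norms at $x_{n_0}(\theta)$ and $x_{n_0}(\theta')$.

If $n$ is large, then $p_i^2\in\cP_n$, and \eqref{sim} and \eqref{gauss} give $|a_i^2-a_i'^2|\le c(a_i^2+a_i'^2)/n$ with $c$ independent of $n$. Hence either $a_i=a_i'=0$ or $a_i'/a_i\in[1/2,2]$. In the second case we divide $p_i$ by $a_i$. Then $W=p(x_{n_0}(\theta))$ and $W'=p(x_{n_0}(\theta'))$ are admissible polynomials of bounded degree in $G=(g_1,\dots,g_{n_0})$.

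Consider an index in $\mathcal I$ and write $r=\beta\beta^\top$. The copies in \eqref{replica} can be realized as $g_a^u=\sum_{v\le M}\beta_{uv}g_{a,v}$, where the $g_{a,v}$ are a relabelling of $g_1,\dots,g_{n_0M}$. Different values of $a$ use disjoint sets of processes. By multilinearity, the evaluations at $G^u$ are therefore fixed linear functions of $x_{n_0M}$. So the two replica moments are $\E q(x_n(\theta))$ and $\E q(x_n(\theta'))$ for the same polynomial $q$, which belongs to $\cP_n$ if $n$ is large. By H\"older's inequality and \eqref{gauss}, both $L^2$-norms of $q$ are at most $c$. By \eqref{sim} the replica moments differ by at most $2c/n\le\gamma$. Now Propositions \ref{signs} and \ref{determinacy} contradict each other. All requirements on $n$ depend only on $m$ and $\varepsilon$.
\end{proof}

\section{Estimation and finite sample guarantees}\label{sec3}

Let $X_1,\dots,X_N$ be independent copies of $X$, with unknown mean. Let $\Gamma$ be the covariance operator of $(X-\E X)\otimes(X-\E X)$. For $L\ge2$ we denote by $\cQ(L)$ the class of distributions with $\E\|X\|^4<\infty$, $C\ne0$ and
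\begin{equation}\label{class}
\|\Gamma\|\le L\|C\|^2 .
\end{equation}
Gaussian laws satisfy \eqref{class} with $L=2$. Scale mixtures $X=\rho X'$ of a centered Gaussian $X'$, with $\E\rho^2=1$, satisfy it with $L=3\E\rho^4$. Linear models $X=\sum_j\zeta_ja_j$ with independent standardized $\zeta_j$ satisfy it with $L=\max(2,\sup_j\E\zeta_j^4-1)$. In these examples $C$ is arbitrary.

We remove the mean by passing to
\[
Y_i=\tfrac12(X_{2i}-X_{2i-1})\otimes(X_{2i}-X_{2i-1}).
\]
These variables have mean $C$ and covariance $\Gamma_Y=\frac12\Gamma+S(C\ot C)S$, where $S$ is the symmetrization on $\cH\otimes\cH$. Hence $\|\Gamma_Y\|\le L\|C\|^2$.

\subsection{A surrogate for the covariance operator}

The vector $x_n(C)$ cannot be estimated well, since an evaluation of $Y_i-C$ has mean square $\tr\Gamma_Y$, which grows with the dimension. We integrate the Gaussian processes out and estimate only the moments in \eqref{sim}. To make relative accuracy possible we first perturb the tensor. Put
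\[
z=n^{-k}\sum_{a\in[n]^{2k}}e_{a,1}\otimes\dots\otimes e_{a,2k},
\]
with orthonormal vectors $e_{a,i}\in H_0$, so that $\|z\|=1$. For $\lambda>0$, $\theta\in\cH\otimes\cH$ and $p\in\cP_n$ define
\[
E_\theta p=\E p(x_n(\theta+\lambda z)),\qquad |p|_\theta=\|p(x_n(\theta+\lambda z))\|_{L^2}.
\]
As a function of $\theta$, $E_\theta p=\sum_{j=0}^n\psi_j(\theta,\dots,\theta)$ with known bounded symmetric $j$-linear forms $\psi_j$. Given a block of $b\ge n$ of the $Y_i$, let $\widehat Ep$ be the $U$-statistic obtained by replacing $\psi_j(\theta,\dots,\theta)$ by the average of $\psi_j(Y_{i_1},\dots,Y_{i_j})$ over distinct indices. We call $\theta$ \emph{compatible} with the block if
\[
\sup\big\{|\widehat Ep-E_\theta p|\;\big|\;p\in\cP_n,\ |p|_\theta\le1\big\}<1/n .
\]
The next result is proved in Section \ref{a5}.

\begin{prop}\label{ustat}
The set of compatible $\theta$ is open in $\cH\otimes\cH$. There is $\kappa=\kappa(m,n)$ such that $C$ is compatible with probability at least $7/8$ whenever $\lambda^2\ge\kappa\|\Gamma_Y\|/b$.
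\end{prop}

The estimator is now defined as follows. Let $n=n(m,\varepsilon)$, $B=\lceil4\log(2/\alpha)\rceil$ and $b=\lfloor N/(6B)\rfloor$. Divide the $Y_i$ into $3B$ blocks of size $b$, with means $\overline Y_1,\dots,\overline Y_{3B}$.
\begin{enumerate}
\item Let $\widehat v$ be a median of $\langle\overline Y_u,\overline Y_{B+u}\rangle$, $u\le B$. Put $\lambda=(2\kappa L\widehat v/b)^{1/2}$ if $\widehat v>0$, and $\lambda=1$ otherwise.
\item Let $\widetilde C$ be the first member of a fixed dense sequence in $\cH\otimes\cH$ which is compatible with more than half of the last $B$ blocks. Put $\widetilde C=0$ if there is none.
\end{enumerate}
We write $\rho_N=\sqrt{L\log(2/\alpha)/N}$.

\begin{thm}\label{main}
For all $m$ and $\varepsilon\in(0,1)$ there is $K=K(m,\varepsilon)$ with the following property. Let the spaces $H_i$, the known tensors $\Delta$, $\alpha\in(0,1)$ and $L\ge2$ be arbitrary, and let $N\ge KL\log(2/\alpha)$. For every distribution in $\cQ(L)$, with probability at least $1-\alpha$ we have $3\lambda\le K\|C\|\rho_N$ and
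\begin{equation}\label{maineq}
\big|d(\widetilde C,\cM)-d(C,\cM)\big|\le\varepsilon\,d(C,\cM)+3\lambda
\end{equation}
simultaneously for all algebraic models $\cM$ of size $m$.
\end{thm}

\begin{proof}
For large $K$ we have $b\ge\max(n,96L)$. The variable $\langle\overline Y_u,\overline Y_{B+u}\rangle$ has mean $\|C\|^2$ and variance
\[
2\langle\Gamma_YC,C\rangle/b+\|\Gamma_Y\|^2/b^2\le3L\|C\|^4/b .
\]
It therefore lies between $\frac12\|C\|^2$ and $\frac32\|C\|^2$ with probability at least $7/8$. By Hoeffding's inequality, more than half of $B$ independent events of probability at least $7/8$ occur, except with probability $e^{-9B/32}\le\alpha/2$. Outside such an exceptional event $\widehat v$ lies in the same interval, and
\[
\kappa\|\Gamma_Y\|/b\le\lambda^2\le3\kappa L\|C\|^2/b .
\]
This gives the bound on $\lambda$.

Now condition on $\lambda$. By Proposition \ref{ustat} and the same argument, $C$ is compatible with more than half of the last $B$ blocks, except with probability $\alpha/2$. By openness, some member of the dense sequence is compatible with the same blocks. Hence $\widetilde C$ is compatible with a majority of blocks, and two majorities have a block in common. For this block the triangle inequality gives $\widetilde C+\lambda z\sim_nC+\lambda z$. Theorem \ref{det} yields
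\[
d(\widetilde C,\cM)\le(1+\varepsilon)\big(d(C,\cM)+\lambda\big)+\lambda\le(1+\varepsilon)d(C,\cM)+3\lambda
\]
for all $\cM$. The same holds with $C$ and $\widetilde C$ interchanged, and \eqref{maineq} follows.
\end{proof}

\begin{Remark}
Since $\{0\}$ is a model, \eqref{maineq} also compares $\|\widetilde C\|$ with $\|C\|$. For models containing $0$, the relative deviation $d(C,\cM)/\|C\|$ can thus be estimated to any given accuracy from a number of observations which is independent of the dimension. As the bound is simultaneous, the model may be chosen after inspecting the data. No eigengap is needed, and a best approximation need not be unique or even exist.
\end{Remark}

\subsection{Tests for a covariance structure}

For $d_0\ge0$ consider the hypothesis $H_0:d(C,\cM)\le d_0$. The choice $d_0=0$ gives a test of the model, and $d_0>0$ a test for a relevant deviation. The following statement is immediate from Theorem \ref{main}.

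\begin{cor}\label{test}
Under the assumptions of Theorem \ref{main}, the test which rejects $H_0$ if
\[
d(\widetilde C,\cM)>(1+\varepsilon)d_0+3\lambda
\]
has level $\alpha$ on $\cQ(L)$. Its power is at least $1-\alpha$ whenever
\[
(1-\varepsilon)\,d(C,\cM)>(1+\varepsilon)d_0+2K\|C\|\rho_N .
\]
\end{cor}

The definition of $\widetilde C$ involves a search. For testing a given system this can be avoided.

\begin{thm}\label{poly}
For each $m$ there is $K$ with the following property. Let $F$ be a system of size $m$ with $\cM_F\neq\emptyset$, let $\dim H_i\le P$ for $i=1,\dots,k$, and let $N\ge KL\log(2/\alpha)$. The hypothesis $d(C,\cM_F)=0$ has a test of level $\alpha$ on $\cQ(L)$ with power at least $1-\alpha$ whenever $d(C,\cM_F)\ge K\|C\|\rho_N$, which uses at most $(NP)^K$ arithmetic operations, square roots and comparisons.
\end{thm}

\begin{proof}
Compute $\lambda$ as before, for a sufficiently large $n=n(m)$. Take $p$ and $\Sigma$ from Proposition \ref{signs} with $\varepsilon=1$ and $\eta=2\lambda$, and the corresponding $\gamma$ and $\mathcal I$ from Proposition \ref{determinacy}. The vectors of replica moments indexed by $\mathcal I$ of all admissible $W'$ with $\P(\sign W'\in\Sigma)\ge3/4$ form a bounded set. Fix a finite $\gamma/4$-net $\mathcal V$ in this set, with respect to the maximum norm.

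In each of the last $B$ blocks divide $p_i$ by $(\widehat Ep_i^2)^{1/2}$ if $\widehat Ep_i^2>0$. Form the polynomials $q$ of the proof of Theorem \ref{det}, one for each index in $\mathcal I$. The block votes for acceptance if the vector of the $\widehat Eq$ is within $\gamma/2$ of $\mathcal V$.

Suppose that $C$ is compatible with the block. As in the proof of Theorem \ref{det}, $W=p(x_{n_0}(C+\lambda z))$ is then admissible, and the $\widehat Eq$ are within $\gamma/4$ of its replica moments. If $d(C,\cM_F)=0$, then $d(C+\lambda z,\cM_F)<\eta$, so $\P(\sign W\in\Sigma)\ge3/4$ and the block accepts. If $d(C,\cM_F)\ge5\lambda$, this probability is at most $1/4$, and acceptance would contradict Proposition \ref{determinacy}. On the event in the proof of Theorem \ref{main} the majority vote is therefore correct.

By Wick's formula, $\widehat E$ of a monomial is a polynomial in $\lambda$ whose coefficients are sums of at most $cb^n$ complete contractions of boundedly many of the tensors $Y_i$ and $\Delta_i$. Each contraction takes at most $cP^c$ operations.
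\end{proof}

\begin{Remark}
The constants, and the net $\mathcal V$, are obtained by compactness. We have no explicit bound for their growth in $m$ or $1/\varepsilon$. The results determine the statistical and computational order of the problem, but do not provide critical values for practical use. The procedures also require an upper bound $L$ in \eqref{class}.
\end{Remark}

\section{Optimality}\label{sec4}

The separation rate of the tests is optimal in $N$, $L$ and $\alpha$ for every nontrivial model, already in a fixed dimension.

\begin{thm}\label{lower}
Let $\cH$ be finite-dimensional. Let $\cM$ be a set of self-adjoint operators on $\cH$ whose closure contains some, but not all, positive definite operators. There is $c_{\cM}>0$ such that for $L\ge2$, $\alpha\le1/8$ and $\rho_N\le1$, no test of $C\in\cM$ with level $\alpha$ on $\cQ(L)$ has power at least $1-\alpha$ against all distributions in $\cQ(L)$ with $d(C,\cM)\ge c_{\cM}\|C\|\rho_N$.
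\end{thm}

\begin{proof}
The positive definite cone is connected and therefore contains a boundary point of $\overline\cM$. Close to it there is a positive definite $C^{1}\notin\overline\cM$ with a positive definite nearest point $C^{0}\in\overline\cM$. For $t\in[0,1]$ the operator $C^{t}=(1-t)C^{0}+tC^{1}$ satisfies $d(C^{t},\cM)=t\|C^{1}-C^{0}\|$.

Put $L'=\max(1,L/3)$. Let $Q_t$ be the law which equals $N(0,L'C^{t})$ with probability $1/L'$ and the point mass at $0$ otherwise. It has covariance $C^{t}$ and $\|\Gamma\|\le(3L'-1)\|C^{t}\|^2$, so $Q_t\in\cQ(L)$. By continuity in total variation, the test has level $\alpha$ at $Q_0$.

The Kullback--Leibler divergence between $Q_t^{\otimes N}$ and $Q_0^{\otimes N}$ is at most $aNt^2/L$, where $a$ depends only on $C^{0}$ and $C^{1}$. If $t$ is a sufficiently small multiple of $\rho_N$, it is less than $\frac14\log(2/\alpha)\le\log(1/(4\alpha))$. By the Bretagnolle--Huber inequality the two error probabilities then add up to more than $2\alpha$.
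\end{proof}

Tensor polynomials contain no contractions. The next result shows that a single contraction, as in the equation $C^2=C$, can destroy every dimension-free guarantee.

\begin{thm}\label{negative}
Let $\cM$ be the set of orthogonal projections on $\R^{9P}$, and let $N$ be fixed. Consider tests of $C\in\cM$ against $d(C,\cM)\ge\|C\|/\sqrt2$ for centered Gaussian data. The smallest possible sum of the two maximal error probabilities tends to $1$ as $P\to\infty$.
\end{thm}

\begin{proof}
Let $C$ have Haar distributed eigenvectors, and let its spectrum consist of $P$ copies of a group of nine eigenvalues $\mu_j$. Under the hypothesis the group has six ones and three zeros. Under the alternative it has one eigenvalue $2$ and eight eigenvalues $1/2$, so that $d^2(C,\cM)\ge3P=\|C\|^2/2$ by the Hoffman--Wielandt inequality.

Both mixtures are rotation invariant, and hence the Gram matrix of the observations is sufficient. It is a sum of $P$ independent copies of $\sum_{j\le9}\mu_jw_jw_j^\top$, with independent $w_j\sim N(0,I_N)$. In both cases $\sum\mu_j=\sum\mu_j^2=6$, so the summands have the same mean and covariance. A sum of $N$ of them has a density on the symmetric matrices. By Prokhorov's theorem the central limit theorem then holds in total variation [see \citet{BC}]. The total variation distance between the two mixtures therefore tends to zero.
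\end{proof}

\appendix
\section{Technical results and proofs}\label{app}

\subsection{Tensors of bounded partition rank}\label{a1}

A tensor $u\otimes v\in H^j$ with $u\in H^J$, $v\in H^{J^c}$ and $J,J^c\ne\emptyset$ is called \emph{split} along $J$. Let $\mathcal R_r^j$ be the set of sums of at most $r$ split tensors, that is, of tensors of partition rank at most $r$. In particular $\mathcal R_r^1=\{0\}$.

Given a finite list of tensors, let $A_s^j$ be the space of tensor polynomials of order $j$ in these tensors and their partial evaluations at $g_1,\dots,g_s$. Let $D_s^j\subset A_s^j$ be the span of the split tensors with both factors in $A_s$. These spaces increase with $s$. Their dimensions are bounded in terms of $s$, $j$, the length of the list and the orders of its members. \emph{Fresh} evaluations use disjoint tuples of processes which have not been used before. They map $A_s$ into some $A_{s'}$.

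Let $f_1,\dots,f_v\in H^J$ be orthonormal, and let $\ell_1,\dots,\ell_q$ be fresh evaluations of the slots in $J$. By independence and \eqref{gauss},
\begin{equation}\label{embed}
\Phi=\Big(\frac1q\sum_{i\le q}\ell_i(f_a)\ell_i(f_{a'})\Big)_{a,a'\le v}
\quad\text{satisfies}\quad \E\|\Phi-I\|^2\le cv^2/q .
\end{equation}

The first lemma removes cancellation from a decomposition.

\begin{lemma}\label{bounded}
For all $j,r$ and $\beta>0$ there are $s,K$ with the following property. Let $f\in H^j$ be a sum of $r$ split tensors, and let $A_s$ be formed from their factors. With probability at least $1-\beta$, $f$ is a sum of at most $K$ split tensors of norm at most $K\|f\|$ with factors in $A_s$.
\end{lemma}

\begin{proof}
List the proper subsets of $[j]$ which contain $1$ in order of nonincreasing size. We treat them one after the other. At each stage there is a remainder $f'$ with $\|f'\|\le c\|f\|$, which is a sum of boundedly many tensors split along sets not yet treated. All factors lie in $A_s$ for a bounded $s$. Initially $f'=f$.

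Let $J$ be the next set, and let $V\subset H^{J^c}$ be spanned by the second factors of the terms split along $J$. Take boundedly many fresh evaluations $\ell_1,\dots,\ell_q$ of the slots in $J^c$. By \eqref{embed} and Markov's inequality, with probability at least $1-2^{-j}\beta$ we have $\Phi\succeq I/2$ for an orthonormal basis $(f_a)$ of $V$, and $\|\ell_i(f')\|\le c\|f'\|$ for all $i$. The tensors
\[
w_i=q^{-1}\sum_{a,a'}(\Phi^{-1})_{aa'}\ell_i(f_{a'})f_a\in V
\]
then have bounded norms, and $\sum_i\ell_i(w)w_i=w$ for $w\in V$.

The split tensors $\ell_i(f')\otimes w_i$ are of the required form. We subtract them from $f'$, which cancels all terms split along $J$. A term $u\otimes v$ split along a later set $J'$ gives rise to the new terms $-\ell_i(u\otimes v)\otimes w_i$. Since $J\not\subset J'$, these are split along $J\cap J'$, which contains $1$ and is smaller than $J$. The new remainder thus has the stated properties, and after the last stage it is zero.
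\end{proof}

The second lemma is a quantitative version of an argument of \citet{BDE}, who differentiate an equation satisfied by a tensor.

\begin{lemma}\label{cross}
For all $j,r$ and $\beta>0$ there are $s,K$ with the following property. If $d(f,\mathcal R^j_r)\le1$ and $D_s^j$ is formed from $f$, then $d(f,D_s^j)\le K$ with probability at least $1-\beta$.
\end{lemma}

\begin{proof}
The case $j=1$ is trivial. Let $j\ge2$ and $q>2^{j+1}r$. The tensors of partition rank at most $r$ in $(\R^q)^{\otimes j}$ lie in the image of a polynomial map in at most $2^{j+1}rq^{j-1}<q^j$ variables. Hence a fixed nonconstant polynomial $p$ vanishes on them.

Label $s=jq$ processes as $g_{u,a}$, and let $Sf\in(\R^q)^{\otimes j}$ have the entries $f(g_{1,a_1},\dots,g_{j,a_j})$. Write $f=f_0+e$ with $f_0\in\mathcal R^j_r$ and $\|e\|\le2$. Then $p(Sf-Se)=0$. Taylor's formula, H\"older's inequality and \eqref{gauss} give
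\[
\|p(Sf)\|_{L^2}\le c\max_{\iota\ne0}\|(\partial^\iota p)(Sf)\|_{L^2},
\]
where $\iota$ runs over multi-indices. The maximum is positive, because some derivative is a nonzero constant. Write a maximizing derivative as $\partial_ah$, where $a\in[q]^j$ and $h$ is $p$ or one of its derivatives. In either case
\begin{equation}\label{pivot}
\|h(Sf)\|_{L^2}\le c\|(\partial_ah)(Sf)\|_{L^2}.
\end{equation}

Let $w\in H^j$ be the mixed Malliavin derivative of $h(Sf)$, taken once with respect to each of $g_{1,a_1},\dots,g_{j,a_j}$. The degree is bounded, so $\E\|w\|^2\le c\|h(Sf)\|_{L^2}^2$. By the chain rule, $w$ is a sum over the partitions of $[j]$. The partition with one block contributes $(\partial_ah)(Sf)f$. Every other partition contributes scalar multiples of products of at least two partial evaluations of $f$. Hence $w-(\partial_ah)(Sf)f\in D_s^j$ and
\[
d(f,D_s^j)\le\|w\|/|(\partial_ah)(Sf)| .
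\]
Now apply Markov's inequality to the numerator, the second part of \eqref{gauss} to the denominator, and use \eqref{pivot}.
\end{proof}

From now on $A_s$ and $D_s$ are formed from $(\theta,\Delta)$.

\begin{lemma}\label{good}
There are integers $s_t\ge t$ and $K_t$, depending only on $m$ and $t$, such that with probability at least $7/8$ the following holds for all $t\ge1$ and $j\le m$.
\begin{itemize}
\item[(i)] $d(f,D^j_{s_t})\le K_t\,d(f,\mathcal R_t^j)$ for all $f\in A_t^j$.
\item[(ii)] Every $f\in D_t^j$ is a sum of at most $K_t$ split tensors of norm at most $K_t\|f\|$ with factors in $A_{s_t}$.
\item[(iii)] For $f\in A_t^j$, $\emptyset\ne J\subsetneq[j]$ and $v\in H^{J^c}$, the contraction of $f$ with $v$ is within $\|f\|\|v\|/t$ of $A^J_{s_t}$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $t$ and $j$ and condition on $g_1,\dots,g_t$. We show that each statement fails with arbitrarily small probability if $s_t$ and $K_t$ are large. A union bound then completes the proof.

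For (i) consider the compact set
\[
T_R=\{f\in A_t^j\mid d(f,\mathcal R^j_t)\le1,\ \|f\|\le R\},
\]
which spans $A_t^j$. Choose a basis of maximal volume in $T_R$. By Cramer's rule all elements of $T_R$ have coordinates in $[-1,1]$. Lemma \ref{cross}, applied to the basis with fresh processes, shows that $\sup_{T_R}d(f,D^j_{s_t})\le K_t$ with the required probability. The constants do not depend on $R$, and the events decrease in $R$. Letting $R\to\infty$ and using homogeneity gives (i).

For (ii) apply Lemma \ref{bounded} to an orthonormal basis of $D_t^j$.

For (iii) regard $f$ as an operator $T:H^{J^c}\to H^J$. Let $u_1,\dots,u_q$ be fresh evaluations of the slots $J^c$ of $f$, and let $\Pi$ be the projection onto their span. Then
\[
\|(I-\Pi)T\|_{\rm op}^2\le\Big\|TT^*-\frac1q\sum_{i\le q}u_i\otimes u_i\Big\|.
\]
Since $\E u_i\otimes u_i=TT^*$, the right side has mean at most $c\|f\|^2/\sqrt q$. Apply this to an orthonormal basis of $A_t^j$.
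\end{proof}

\subsection{Fitting a model by partial evaluations}\label{a2}

The next lemma confines the unknowns of any system to a space of bounded dimension. The idea of finding free generators in an ultraproduct is due to \citet{ESS}, who used it to reprove the small subalgebra theorem of \citet{AH}. Here we also have to control norms.

\begin{lemma}\label{retract}
For all $m$ and $\varepsilon>0$ there is $s$ with the following property. Suppose that (i)--(iii) hold, that $F$ is a system of size $m$, and that $F_i(\tau,\Delta)=0$ for $i\ge1$. Then there is a list $\tau'$ of tensors in $A_s$ with $F_i(\tau',\Delta)=0$ for $i\ge1$ and
\[
\|\theta-F_0(\tau',\Delta)\|\le(1+\varepsilon)\|\theta-F_0(\tau,\Delta)\| .
\]
\end{lemma}

\begin{proof}
Suppose that there is a counterexample for each $s=\nu\in\mathbb N$. We pass to ultraproducts along a free ultrafilter on $\mathbb N$, where all orders may be assumed constant, and keep the names $\theta,\Delta,\tau,F$. Scalars and norms now lie in the ultrapower $\F$ of $\R$. Let $\cO\subset\F$ be the ring of finite elements, that is, of those bounded by an ordinary integer. It is a valuation ring, so finitely generated torsion-free $\cO$-modules are free.

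Let $\Lambda^j$ be the $\cO$-module of tensors of order $j$ with finite norm. Let $A^j\subset\Lambda^j$ consist of those which lie in the ultraproduct of the spaces $A_t^j$ for some ordinary integer $t$. Both $\Lambda$ and $A$ are closed under products and permutations. Write $\dec\Lambda^j$ and $\dec A^j$ for the finite sums of split tensors with factors in $\Lambda$ and $A$, respectively.

\medskip\noindent\emph{Step 1: three properties.} Let $j\le m$.

(a) \emph{An element of $\Lambda^j$ of finite partition rank lies in $\dec\Lambda^j$.} This follows from Lemma \ref{bounded}, after rescaling one factor of each term to norm one. In particular $Q^j=\Lambda^j/\dec\Lambda^j$ is torsion-free.

(b) \emph{For $\eta\in\cO$ we have $A^j\cap(\eta\Lambda^j+\dec\Lambda^j)=\eta A^j+\dec A^j$.} Let $f$ belong to the left side. For large $t$, its orthogonal projection $f_0$ onto $D_{s_t}^j$ satisfies $\|f-f_0\|\in\eta\cO$ by (i), and $f_0\in\dec A^j$ by (ii).

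(c) Let $\overline\Lambda^j$ be the Hilbert space obtained from $\Lambda^j$ by identifying tensors at infinitesimal distance. Let $\Pi$ be the orthogonal projection onto the closure $\overline A^j$ of the image of $A^j$. \emph{Then $\Pi$ commutes with permutations, and $\Pi(u\otimes v)=\Pi u\otimes\Pi v$.} Indeed, $\Pi u\otimes\Pi v\in\overline A^j$ and
\[
u\otimes v-\Pi u\otimes\Pi v=(u-\Pi u)\otimes v+\Pi u\otimes(v-\Pi v).
\]
By (iii) with $t\to\infty$, the contractions of $f\in A^j$ with $v$ and with $\Pi u$ lie in $\overline A$. So both terms on the right are orthogonal to $f$.

\medskip\noindent\emph{Step 2: generators.} We keep two finite lists $U\subset A$ and $V\subset\Lambda$. Initially $U$ contains $\theta$ and the $\Delta_i$, and $V$ contains the $\tau_i$ and the residual $\theta-F_0(\tau,\Delta)$. Zeros are omitted and the other entries are rescaled to norm one. For $j=m,m-1,\dots,1$ we proceed as follows.

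Let $\mathsf M\subset Q^j$ be generated by the classes of all listed tensors of order $j$ and their permutations. Let $\mathsf M_0$ be the submodule generated in this way by $U$, and put
\[
\mathsf M_1=\{y\in\mathsf M\mid\eta y\in\mathsf M_0\text{ for some }\eta\in\cO\setminus\{0\}\}.
\]
The module $\mathsf M/\mathsf M_1$ is torsion-free and hence free. Therefore $\mathsf M=\mathsf M_1\oplus\mathsf M_2$ with free modules of finite rank. Averaging the projection onto $\mathsf M_1$ over the permutations makes both summands invariant.

Every $y\in\mathsf M_1$ has a representative in $A^j$. Indeed, $\eta y$ is represented by some $f\in A^j$. By (b) we have $f\in\eta f'+\dec A^j$ with $f'\in A^j$, and $f'$ represents $y$ because $Q^j$ is torsion-free. Lifting bases and averaging again, we obtain equivariant $\cO$-linear lifts of $\mathsf M_1$ into $A^j$ and of $\mathsf M_2$ into $\Lambda^j$. Denote their images by $P_1^j$ and $P_2^j$, and put $P^j=P_1^j\oplus P_2^j$. Then $P^j\cap\dec\Lambda^j=\{0\}$.

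The members of $V$ of order $j$ lie in $P^j+\dec\Lambda^j$. Those of $U$ lie in $P_1^j+\dec A^j$, by (b) with $\eta=0$. We append the factors of the split terms to $V$ and $U$, respectively, and continue with $j-1$.

At the end, all members of $V$ are tensor polynomials with coefficients in $\cO$ in the elements of the $P^j$. The members of $U$ are such polynomials in the elements of the $P_1^j$ alone.

\medskip\noindent\emph{Step 3: the generators are free.} By invariance, $P^J$ is well defined for every finite set $J$ of labels, with $P^J=\{0\}$ if $|J|>m$. Choose a basis of each $P^J$. No nontrivial $\F$-linear combination of such a basis has finite partition rank. Otherwise we could scale the coefficients into $\cO$ and obtain from (a) a nonzero element of $P^J\cap\dec\Lambda^J$.

A \emph{monomial} on a finite set $I$ is a product of basis elements along the blocks of a partition of $I$. We show by induction on $|I|$ that the monomials are linearly independent over $\F$. Take a nontrivial relation and a largest block $J$ occurring in it. The case $J=I$ has just been excluded. Otherwise the relation has the form $\sum_aw_a\otimes y_a+y=0$. Here $(w_a)$ is the basis of $P^J$, the $y_a$ are combinations of monomials on $I\setminus J$, and no monomial in $y$ has a block containing $J$. By induction some $y_a$ is nonzero. Contract the slots in $I\setminus J$ with a product of vectors which is not orthogonal to this $y_a$. Each monomial of $y$ becomes split, because at least two of its blocks meet $J$. We obtain a nontrivial combination of the $w_a$ of finite partition rank, which is impossible.

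\medskip\noindent\emph{Step 4: a retraction.} By Step 3, any equivariant $\cO$-linear maps $\varphi:P^j\to A^j$ extend to an $\F$-linear map on all tensor polynomials in the generators which respects products and permutations. We let $\varphi$ be the identity on $P_1^j$. Then $\varphi$ fixes $\theta$ and $\Delta$.

To define $\varphi$ on $P_2^j$, take a real number $\delta>0$. Send each basis element $w$ to an element of $A^j$ whose class in $\overline\Lambda^j$ is within $\delta$ of $\Pi w$, and average this map over conjugation by permutations. The permutations commute with $\Pi$ and act on $P_2^j$ by matrices over $\cO$. Hence the class of $\varphi(w)$ tends to $\Pi w$ as $\delta\to0$, for every $w\in P^j$.

If the residual is nonzero, its normalization $e$ is a fixed polynomial over $\cO$ in the generators. By (c) the class of $\varphi(e)$ tends to $\Pi e$, which has norm at most one. Thus $\|\varphi(e)\|\le1+\varepsilon$ for small $\delta$. For $\tau'=\varphi(\tau)$ we have
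\[
F_i(\tau',\Delta)=\varphi\big(F_i(\tau,\Delta)\big)=0\quad(i\ge1),\qquad
\theta-F_0(\tau',\Delta)=\varphi\big(\theta-F_0(\tau,\Delta)\big).
\]
So $\tau'$ satisfies the assertion, also if the residual is zero. It lies in the ultraproduct of the $A_t$ for an ordinary integer $t$. By \L o\'s's theorem, the $\nu$th counterexample has such a solution in $A_t\subset A_\nu$ for some $\nu\ge t$. This is a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{signs}}\label{a3}

Let $\omega=(1+\varepsilon)^{1/3}$, and take $s$ from Lemma \ref{retract} for the factor $\omega$. By \eqref{embed} there is $q$ such that, with probability at least $7/8$, fresh complete evaluations $\ell_1,\dots,\ell_q$ satisfy
\begin{equation}\label{emp}
\omega^{-1}\|f\|\le\|f\|_*:=\Big(\frac1q\sum_{i\le q}\ell_i(f)^2\Big)^{1/2}\le\omega\|f\|\qquad(f\in A_s^j,\ j\le m).
\end{equation}
Put $n_0=s+mq$. Parametrize lists $\tau'$ in $A_s$ by their coefficients $y$ with respect to the permuted products of partial evaluations. A fresh complete evaluation of such a product is a product of entries of $x=x_{n_0}(\theta)$. Therefore the statement
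\begin{equation}\label{formula}
\exists y:\quad\|F_i(\tau',\Delta)\|_*^2=0\ \ (i\ge1),\qquad\|\theta-F_0(\tau',\Delta)\|_*^2<\omega^4\eta^2
\end{equation}
is a fixed first-order formula in $(x,F,\eta)$ over the real numbers. By the Tarski--Seidenberg theorem it is equivalent to a condition $\sign p(x,F,\eta)\in\Sigma$.

With probability at least $3/4$, both \eqref{emp} and (i)--(iii) hold. On this event $d(\theta,\cM_F)<\eta$ implies \eqref{formula} by Lemma \ref{retract}, and \eqref{formula} implies $d(\theta,\cM_F)<\omega^3\eta$. \qed

\subsection{Proof of Proposition \ref{determinacy}}\label{a4}

For a finite list $\mathbf t$ of symmetric tensors, scalars included, let $\chi(\mathbf t)\in\R^{\mathbb N}$ be the family of all complete contractions without loops. Such a contraction is formed by taking finitely many copies of members of $\mathbf t$ and pairing all their slots, never two slots of the same copy. By the Cauchy--Schwarz inequality it is bounded by the product of the norms. Squared norms of members and products of coordinates of $\chi$ are again coordinates. Let $\mathbf t^+$ be the list $\mathbf t$, extended by the evaluations of one slot of each nonscalar member at a single new isonormal process $g$.

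\medskip\noindent\emph{Claim. If $\chi(\mathbf t_\nu)$ and $\chi(\mathbf t'_\nu)$ converge to the same point, then $\chi(\mathbf t_\nu^+)$ and $\chi(\mathbf t_\nu'^+)$ converge in distribution to the same law.}

\medskip The norms of the members are bounded. Let $\rho$ be the sum of the squared norms of the new members, which is a sum of coordinates of $\chi$. As the squared norm of a Gaussian vector with bounded second moment, it satisfies $\E e^{a\rho}\le2$ for some $a>0$, uniformly in $\nu$. Each coordinate is bounded by a polynomial in $\rho$. Hence both sequences are tight, and their moments converge along weakly convergent subsequences.

Each new member contains $g$ once. By Wick's formula, every moment of $\chi(\mathbf t^+)$ is therefore a fixed finite sum of coordinates of $\chi(\mathbf t)$. So any two subsequential limits $\mu,\mu'$ of the two sequences have the same moments. For a monomial $q$, the signed measures $\E_\mu[q;\rho\in\cdot]$ and $\E_{\mu'}[q;\rho\in\cdot]$ have the same moments and an exponential moment, and are thus equal. Consequently the restrictions of $\mu$ and $\mu'$ to $\{\rho\le R\}$ have the same moments. On this set every coordinate is bounded, so the restrictions coincide. Letting $R\to\infty$ proves the claim.

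\medskip By the claim, the law of $\chi(\mathbf t^+)$ is a function of $\chi(\mathbf t)$ which extends continuously to the closure of the range of $\chi$. The claim therefore also holds for random lists whose contractions converge in distribution to the same law, and it can be iterated.

Now suppose the proposition is false. Then there are admissible $W_\nu,W'_\nu$ whose sign probabilities differ by at least $1/2$, while the difference of their replica moments tends to zero for every index with rational $r$. Write $W_{\nu,i}=\sum_{j\le D}I_j(t_{\nu,ij})$ as a sum of multiple Wiener--It\^o integrals with symmetric kernels. Let $\mathbf t_\nu$ be the list of these kernels, and define $\mathbf t_\nu'$ likewise.

By the diagram formula [see \citet{Jan}], \eqref{replica} is a polynomial of bounded degree in $(r_{uv})_{u<v}$. The coefficient of $\prod r_{uv}^{e_{uv}}$ is a fixed positive multiple of the contraction in which $e_{uv}$ slots join a kernel of $W_{i_u}$ to a kernel of $W_{i_v}$. Since the correlation matrices have nonempty interior, $\chi(\mathbf t_\nu)-\chi(\mathbf t_\nu')\to0$. Along a subsequence both sequences converge.

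Iterating the claim $M$ times shows that the complete evaluations of the kernels at $g_1,\dots,g_M$ have the same joint limit law for both sequences. For the isonormal process $G=M^{-1/2}\sum_{v\le M}g_v$ we have
\[
\Big\|I_j(t)-M^{-j/2}\sum_{v_1,\dots,v_j\ \rm distinct}t(g_{v_1},\dots,g_{v_j})\Big\|_{L^2}\le\frac{c\|t\|}{\sqrt M},
\]
because the tuples with a repeated index form a fraction at most $j^2/M$ of all tuples. As $M$ is arbitrary, $W_\nu$ and $W_\nu'$ converge along a subsequence to the same law. Their second moments have the same limits, so eventually the same coordinates vanish. By \eqref{gauss}, the remaining coordinates of the limit have no atom at zero. Hence the sign vectors have the same limit law, a contradiction. \qed

\subsection{Proof of Proposition \ref{ustat}}\label{a5}

Write $x_n(\theta+\lambda z)=(y(\theta)+\lambda Z,y_\Delta)$, where $y(\theta)$, $Z$ and $y_\Delta$ collect the evaluations of $\theta$, $z$ and $\Delta$. The vector $Z$ is independent of the other two. It is a polynomial function of the variables $g_u(e_{a,i})$, and this function is surjective: if we set $g_u(e_{a,i})=0$ for $u\ne a_i$, each entry of $Z$ becomes a product of its own variables.

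It follows that $\|q(Z)\|_{L^2}$ is a norm on the polynomials $q$ of degree at most $n$, and differentiation is bounded in this norm. Conditioning on $y(\theta)$ and $y_\Delta$, we obtain
\begin{equation}\label{deriv}
|\partial_{a_1}\cdots\partial_{a_j}p|_\theta\le c\lambda^{-j}|p|_\theta\qquad(p\in\cP_n)
\end{equation}
for derivatives in the coordinates belonging to $\theta$.

Moreover, $|p|_\theta=0$ if and only if $p(\cdot,y_\Delta)$ is almost surely the zero polynomial. The space of these $p$ does not depend on $\theta$, and $E_\theta$ and $\widehat E$ vanish on it. On the finite-dimensional quotient, the norm $|\cdot|_\theta$ and the functional $E_\theta$ depend continuously on $\theta$. This proves openness.

Put $\xi_i=Y_i-C$. In the Hoeffding decomposition, $\widehat Ep-E_Cp$ is a sum over $j=1,\dots,n$ of orthogonal degenerate $U$-statistics. The $j$th kernel is $1/j!$ times the $j$th derivative of $\theta\mapsto E_\theta p$ at $C$, applied to $(\xi_1,\dots,\xi_j)$. This derivative is a sum of boundedly many terms
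\[
T=\E_g\Big[h(g)\prod_{i\le j}\xi_i(g_{a_i})\Big],\qquad
h(g)=(\partial_{a_1}\cdots\partial_{a_j}p)(x_n(C+\lambda z)).
\]
Here each $a_i$ is a tuple of $2k$ distinct indices, $\xi_i(g_{a_i})$ is the corresponding evaluation, and $\E_g$ integrates over the Gaussian processes only. Let $g'$ be an independent copy of $g$, and regard $\Gamma_Y=\E\,\xi_1\otimes\xi_1$ as a tensor of order $4k$. Since the $\xi_i$ are independent,
\[
\E T^2=\E_{g,g'}\Big[h(g)h(g')\prod_{i\le j}\Gamma_Y(g_{a_i},g'_{a_i})\Big].
\]
Each factor $\Gamma_Y(g_{a_i},g'_{a_i})$ is a Gaussian polynomial with $L^2$-norm $\|\Gamma_Y\|$. This is why the Hilbert--Schmidt norm of $\Gamma_Y$ appears rather than its trace. H\"older's inequality, \eqref{gauss} and \eqref{deriv} give $\E T^2\le c|p|_C^2(\|\Gamma_Y\|/\lambda^2)^j$. The variance of the $j$th $U$-statistic carries the factor $\binom bj^{-1}\le(j/b)^j$, and so
\[
\E\big(\widehat Ep-E_Cp\big)^2\le c|p|_C^2\sum_{j=1}^n\Big(\frac{\|\Gamma_Y\|}{b\lambda^2}\Big)^j\le\frac{c\,|p|_C^2}{\kappa}\qquad(\kappa\ge1).
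\]
Summing over an orthonormal basis of the quotient space yields
\[
\E\sup_{|p|_C\le1}\big(\widehat Ep-E_Cp\big)^2\le c/\kappa,
\]
where $c$ depends only on $m$ and $n$. Markov's inequality with $\kappa=\max(1,8cn^2)$ completes the proof. \qed

\end{document}
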